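# Big line or big convex polygon, up to a quasi-polynomial factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $ES_\ell(n)$ be the least $N$ such that every set of $N$ points in the plane contains $\ell$ collinear points or $n$ points in convex position. We prove that $ES_\ell(n)\le \ell\cdot 2^{n+O(\log^3 n)}$, uniformly in $\ell\ge3$. The dependence on $\ell$ is optimal. The error term is new even in the classical Erdős–Szekeres problem ($\ell=3$), where the best previous bound was $2^{n+O(n^{1/3})}$. We also raise the lower bound to $(1-o(1))(\ell-1)2^{n-3}$.

## 1. Introduction

Write $ES(n)=ES_3(n)$. All logarithms are to base 2. Erdős and Szekeres [6, 7] proved that $2^{n-2}+1\le ES(n)\le\binom{2n-4}{n-2}+1$ and conjectured that the lower bound is exact. Suk [11] proved $ES(n)\le 2^{n+O(n^{2/3}\log n)}$. Holmsen, Mojarrad, Pach and Tardos [8] reduced the error term to $O(\sqrt{n\log n})$. Recently Hu, Shao and Shen [9] obtained
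$$ES(n)\le 2^{n+O(n^{1/3})}.$$
For general $\ell$, Conlon, Fox, He, Mubayi, Suk and Verstraëte [5] gave the bounds
$$(3\ell-1)2^{n-5}<ES_\ell(n)\le \ell^2\, 2^{n+O(\sqrt{n\log n})}$$
and asked for the correct dependence on $\ell$. We improve all of these upper bounds.

**Theorem 1.** *There is an absolute constant $C$ such that, for all $\ell,n\ge3$,*
$$ES_\ell(n)\le \ell\cdot 2^{\,n+C\log^3 n}.$$
*In particular, $ES(n)\le 2^{n+O(\log^3n)}$.*

Thus the Erdős–Szekeres conjecture holds up to a factor that is quasi-polynomial in $n$. We also improve the lower bound.

**Theorem 2.** *For all $\ell,n\ge3$,*
$$ES_\ell(n)>\begin{cases}(\ell-1)2^{n-3}&\text{if $n$ is odd,}\\ (\ell-1)2^{n-3}-(\ell-3)2^{n/2-2}&\text{if $n$ is even.}\end{cases}$$

For $\ell\ge4$, this exceeds the lower bound of [5] when $n=5$ and when $n\ge7$.

### Method

A set without long cups or caps can be encoded by binary words, or lattice paths [2, 9, 10]. The words initially have length about $2n$, and we want to reduce this to about $n$. Hu, Shao and Shen showed that the words can be shortened if they are all close to one another. Their loss of $2^{O(n^{1/3})}$ comes from discarding points to make the words close.

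We keep all the points, apart from an exceptional set that is counted directly. We partition them into a possibly huge number of parts and shorten the words in each part separately. We need not pay for the number of parts, because a shortened word determines its part up to $n^{O(\log n)}$ choices. There are three new ingredients.

* Words can be shortened so that the old word is approximately recoverable from the new one (Section 3).
* Any set of points with close words is sorted into shortenable sets by a decision tree of $O(\log n)$ half-plane tests (Section 4).
* These local trees can be merged into one partition in which any set of points with close words meets few parts (Section 5).

The joining argument in Lemma 5, the exact recording of steep parts of a word, and the geometric decrease of the excess length are adapted from [9]. Lemma 7 is in the spirit of the density theorem for semi-algebraic relations [1]. Section 5 is inspired by interior-point algorithms in differential privacy [3, 4]. The proofs use none of these results as a black box.

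## 2. Labellings and words

Until the last step of Section 6, $n$ is sufficiently large and $P$ is a finite set with **no $n$ collinear points and no $n$ points in convex position**. Implicit constants are absolute.

We may assume that the points of $P$ have distinct $x$-coordinates. Write $p<q$ if $p$ is to the left of $q$, and let $\theta_{pq}$ be the slope of $pq$. A *cup* (*cap*) of length $k\ge0$ is a sequence $p_0<\dots<p_k$ whose consecutive slopes strictly increase (decrease). Cups and caps in $P$ have length less than $n$.

A *labelling of type $(A,B)$* of a set $X\subseteq P$, where $A,B\le n$, gives each $p\in X$ real *thresholds*
$$\alpha_p(1)\le\dots\le\alpha_p(A),\qquad \beta_p(1)\le\dots\le\beta_p(B),$$
such that for all $p<q$ in $X$ there are indices $i,j$ with
$$\alpha_q(i)\le\theta_{pq}\le\alpha_p(i),\qquad \beta_p(j)\le\theta_{pq}\le\beta_q(j).\tag{1}$$
We say that such an index $i$ *covers* $pq$. A labelling restricts to any subset.

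A half-turn of the plane preserves slopes, exchanges cups with caps, and exchanges the roles of $\alpha$ and $\beta$. We refer to this as *symmetry*.

Covering indices strictly increase along a cup. Indeed, if $o<p<q$ is a cup and $i,i'$ cover $op,pq$, then $\alpha_p(i)\le\theta_{op}<\theta_{pq}\le\alpha_p(i')$.

Let $a_p^-(\theta)$ and $a_p^+(\theta)$ count the indices $i$ with $\alpha_p(i)<\theta$ and with $\alpha_p(i)\le\theta$, respectively. Define $b_p^\pm(\theta)$ from $\beta_p$ in the same way. By (1),
$$a_q^+(\theta_{pq})>a_p^-(\theta_{pq}),\qquad b_p^+(\theta_{pq})>b_q^-(\theta_{pq})\qquad(p<q).\tag{2}$$

List the thresholds of $p$ in nondecreasing order, with $\alpha$-thresholds first in case of equality. Their types form the *word* $w_p\in\{\alpha,\beta\}^{A+B}$. Call a pair $pq$ *tied* if $\theta_{pq}$ is a threshold of $p$ or of $q$.

**Lemma 3.** *The set $P$ has a labelling of type $(n,n)$. In any labelled set of $N$ points, at most $2n^2N$ pairs are tied, and at most $5n^2$ points have any given word. In particular, $|P|\le5n^24^n$.*

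*Proof.* Let $\alpha_p(i)$ be the least last slope of a cup of length $i$ ending at $p$. If there is no such cup, use a fixed number larger than all slopes in $P$. These numbers are nondecreasing in $i$.

Given $p<q$, let $i-1$ be the greatest length of a cup ending at $p$ with all slopes less than $\theta_{pq}$. Appending $q$ shows that $i\le n$ and $\alpha_q(i)\le\theta_{pq}$. Maximality gives $\alpha_p(i)\ge\theta_{pq}$. Define $\beta$ by symmetry.

Each point has at most $2n$ thresholds, and each line has fewer than $n$ points. This bounds the number of tied pairs.

If $p<q$ is not tied, then (1) gives $\alpha_q(i)<\beta_q(j)$ and $\beta_p(j)<\alpha_p(i)$, so $w_p\ne w_q$. Hence if $N$ points have the same word, then $\binom N2\le2n^2N$, so $N\le5n^2$. ∎

Let $a(w,s)$ and $b(w,s)$ count the letters $\alpha$ and $\beta$ among the first $s$ letters of $w$. For words of equal length, put
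$$d(w,w')=\max_s|a(w,s)-a(w',s)|=\max_s|b(w,s)-b(w',s)|.$$
Call a pair $p<q$ of a labelled set *$G$-tight* if
$$a_q^-(\theta_{pq})\le a_p^+(\theta_{pq})+G,\qquad b_p^-(\theta_{pq})\le b_q^+(\theta_{pq})+G.$$

For a positive integer $g$, cut a word into consecutive *blocks* of length $g$, ignoring a final shorter piece. A block is *unbalanced* if one of the two letters occurs fewer than $g/4$ times in it. The *$g$-signature* of the word lists the positions of the unbalanced blocks and the number of letters $\alpha$ preceding each of them.

**Lemma 4.** *If $p<q$, the words $w_p,w_q$ have the same $g$-signature, and $d(w_p,w_q)\le g/4$, then $pq$ is $3g$-tight.*

*Proof.* For a block occupying positions $u+1,\dots,u+g$, we have
$$b(w_q,u+g)\ge b(w_p,u).$$
For a balanced block this follows from the distance bound. For an unbalanced block it follows from $b(w_q,u)=b(w_p,u)$.

Put $\theta=\theta_{pq}$, $s=a_p^+(\theta)+b_p^+(\theta)$ and $t=a_q^-(\theta)+b_q^-(\theta)$. If $t\ge s+2g$, then some block has $s\le u$ and $u+g\le t$. This gives
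$$b_q^-(\theta)=b(w_q,t)\ge b(w_p,s)=b_p^+(\theta),$$
contrary to (2). Therefore $t<s+2g$, and
$$a_q^-(\theta)=a(w_q,t)\le a(w_q,s)+2g\le a(w_p,s)+3g=a_p^+(\theta)+3g.$$
The other inequality follows by exchanging $p$ with $q$ and $a$ with $b$. ∎

Now let $X$ have a labelling of type $(A,B)$, and let $G,\Delta$ be positive integers with
$$\Delta<\min(A,B),\qquad A+B-4\Delta-4G-2\ge n.\tag{3}$$
A cup is *long* if its length is at least $A-\Delta$. A cap is *long* if its length is at least $B-\Delta$. A subset of $X$ is *short* if it is the union of a set with no long cup and a set with no long cap. Singletons are short, and so are subsets of short sets.

**Lemma 5.** *Assume (3). Suppose that $Q_1,Q_2\subseteq X$, that $Q_1$ lies entirely to the left of $Q_2$, and that every pair in $Q_1\times Q_2$ is $2G$-tight. Then $Q_1$ or $Q_2$ is short.*

*Proof.* Suppose that neither is short. Some point of $Q_1$ is the left endpoint of both a long cup and a long cap in $Q_1$. Otherwise, splitting $Q_1$ according to whether a point starts a long cup would show that it is short. Likewise, some point of $Q_2$ is the right endpoint of both a long cup and a long cap in $Q_2$.

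Take the line supporting both cups from below, and let $\theta$ be its slope. Let $p$ be the rightmost vertex of the first cup on this line, and let $q$ be the leftmost vertex of the second cup on it.

The edges of the first cup with slope greater than $\theta$ are those after $p$. Their covering indices strictly increase and exceed $a_p^+(\theta)$, so there are at most $A-a_p^+(\theta)$ of them. Similarly, the second cup has at most $a_q^-(\theta)$ edges with slope less than $\theta$. Each cup has at most one edge of slope exactly $\theta$.

Take the edges of the first cup with slope less than $\theta$, then one edge along the supporting line, then the edges of the second cup with slope greater than $\theta$. This is a cup of length at least
$$\bigl(a_p^+(\theta)-\Delta-1\bigr)+1+\bigl(A-\Delta-a_q^-(\theta)-1\bigr)\ge A-2\Delta-2G-1.$$
By symmetry, there is a cap of length at least $B-2\Delta-2G-1$ with the same endpoints. By (3), their union has at least $n$ points in convex position, a contradiction. ∎

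## 3. Shortening words

**Lemma 6.** *Let $K,m$ be positive integers and $\Delta=K(m+1)<\min(A,B)$. Let $Q$ be a short set with a labelling of type $(A,B)$. One can give each point of $Q$ a* record, *from a set of size at most $2(2n)^{2K}$ depending only on $n$ and $K$, with the following properties.*

1. *The points with any given record have a new labelling, of type $(A-Km,B)$ or $(A,B-Km)$.*
2. *If $p,q$ have the same record, their old and new words satisfy*
$$d(w_p,w_q)\le d(w'_p,w'_q)+m.$$
*This holds even if $p,q$ come from different applications of the lemma with the same $K$, $m$ and $A+B$.*

*Proof.* Partition $Q$ into a set with no long cup and a set with no long cap. The first entry of the record says which of these contains the point. By symmetry, assume that $Q$ has no long cup. (The argument works for either fixed rule for ordering equal $\alpha$- and $\beta$-thresholds.)

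Put $\alpha_p(0)=-\infty$. For $0\le u<v\le A$, a *$(u,v)$-cup* is a cup in which every edge $p<q$ satisfies
$$\alpha_p(u)<\theta_{pq}<\alpha_q(v).\tag{4}$$

*Step 1: choosing breakpoints.* We refine $Q$ in $K$ rounds. After round $k$, the classes are indexed by sequences $0=i_0<i_1<\dots<i_k\le A$. We maintain the following invariant:

> Every point $p$ of the class ends a cup in $Q$ of length at least $i_k-k(m+1)$, all of whose slopes are less than $\alpha_p(i_k)$.

This is trivial for $k=0$. Let $Z$ be a class after round $k<K$, and put $u=i_k$. Since $Q$ has no long cup, $u<A$. For $p\in Z$ and $u<v\le A$, let $L_p(v)$ be the greatest length of a $(u,v)$-cup in $Z$ ending at $p$.

By (4), such a cup can be appended to the cup that the invariant provides at its first vertex. Thus $p$ ends a cup of length at least
$$u-k(m+1)+L_p(v),\tag{5}$$
with all slopes less than $\alpha_p(v)$. As there is no long cup, $A-u-L_p(A)\ge m+1$.

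The function $v-u-L_p(v)$ is at most 1 at $v=u+1$ and increases by at most 1 at each step. So it equals $m+1$ for some $v$. Assign to $p$ the least such $v$ as its value of $i_{k+1}$. By (5), the invariant is preserved.

*Step 2: the new labelling.* Let $Z$ be a final class, and let $(u,v)=(i_{k-1},i_k)$ with $1\le k\le K$. Every $(u,v)$-cup in $Z$ has length at most $L=v-u-m-1$.

Let $\mu_p(j)$ be the least last slope of a $(u,v)$-cup of length $j$ in $Z$ ending at $p$, or $+\infty$ if there is none. Replace the $L+m$ thresholds $\alpha_p(u+1),\dots,\alpha_p(v-1)$ by the $L$ thresholds
$$\gamma_p(j)=\min\{\mu_p(j),\ \alpha_p(u+j+m)\},\qquad 1\le j\le L.$$
Do this for each $k$, and retain all other thresholds.

Covering indices along a $(u,v)$-cup exceed $u$ and strictly increase. Hence $\mu_p(j)\ge\alpha_p(u+j)$, and
$$\alpha_p(u+j)\le\gamma_p(j)\le\alpha_p(u+j+m).\tag{6}$$
Since $\gamma_p$ is nondecreasing, so is the whole new sequence.

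We check (1) for a pair $p<q$ in $Z$ with slope $\theta$. There is nothing to prove if a retained index covers it. Otherwise it is covered by an index $i$ strictly between two consecutive breakpoints $u,v$, and by neither of these. It therefore satisfies (4).

Let $j_1-1$ be the greatest length of a $(u,v)$-cup in $Z$ ending at $p$ with all slopes less than $\theta$. Then $j_1\le L$ and $\mu_q(j_1)\le\theta\le\mu_p(j_1)$. Put
$$j=\max\{j_1,\ i-u-m\}\le L.$$
Both terms defining $\gamma_p(j)$ are at least $\theta$, and at least one term defining $\gamma_q(j)$ is at most $\theta$. So the pair is covered.

*Step 3: comparing words.* The rest of the record of $p$ consists of $i_1,\dots,i_K$ and the positions $s_1<\dots<s_K$ in $w_p$ of the thresholds $\alpha_p(i_1),\dots,\alpha_p(i_K)$. Step 2 gives property 1.

Put $s_0=0$. The letter at position $s_k$ moves to position $s_k-km$. By (6), a letter $\beta$ between positions $s_{k-1}$ and $s_k$ moves left by between $(k-1)m$ and $km$ places. Letters after position $s_K$ move left by exactly $Km$ places.

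For $s_{k-1}\le s<s_k$, put $s'=\min\{s-(k-1)m,\ s_k-km\}$. For $s\ge s_K$, put $s'=s-Km$. Then
$$b(w_p,s)\le b(w'_p,s')\le b(w_p,s)+m.$$
Since $s'$ depends only on $s$, $m$ and the record, property 2 follows. ∎

## 4. Shallow decision trees for tight sets

Half-planes may be open or closed. Let $X$ be a finite set with some maps $\phi:X\to\mathbb R^2$, called *features*. A *test* asks whether $\phi(p)\in H$, for a given feature $\phi$ and half-plane $H$. A *decision tree* is a binary tree with a test at each internal node. We identify a leaf with the set of **all** points of $X$ that reach it.

For a labelled set $X$ we use $A+B+1\le2n+1$ features. One is $p\mapsto p$. The others are
$$p\longmapsto\bigl(t_p,\ y(p)-t_p\,x(p)\bigr),$$
where $t_p=\alpha_p(i)$ for a fixed $i$, or $t_p=\beta_p(j)$ for a fixed $j$. If $z$ is a fixed point, then for $p$ on a given side (left or right) of $z$, comparing $t_p$ with $\theta_{pz}$ is a test. Indeed, it amounts to comparing $t_p\,x(z)+y(p)-t_p\,x(p)$ with $y(z)$.

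We use the following averaging fact. Let $|Y|=N$, let $E\subseteq Y\times Y$ have size at least $\delta N^2$, and let $\psi:E\to\mathbb R$.

> $(*)$ For some $z\in Y$, at least $\delta^2N^2/2$ pairs $(p,q)\in E$ satisfy $(p,z)\in E$ and $\psi(p,z)\le\psi(p,q)$.

Indeed, the number of suitable triples $(p,q,z)$, allowing $z=q$, is at least $\frac12\sum_p\deg(p)^2\ge\delta^2N^3/2$. The same statement holds with the two coordinates exchanged.

**Lemma 7.** *Let $Y\subseteq P$ have $N$ points. Let $E\subseteq Y\times Y$ have size at least $\delta N^2>0$, and suppose that $x(p)<\xi<x(q)$ for all $(p,q)\in E$. Then there are a point $z\in Y$, regions $R_1\subseteq\{x<\xi\}$ and $R_2\subseteq\{x>\xi\}$, each an intersection of at most three half-planes, and a set $E'\subseteq E\cap(R_1\times R_2)$, such that:*

* *$|E'|\ge\delta^4N^2/32$;*
* *$(p,z)\in E$ for every $(p,q)\in E'$;*
* *$\theta_{pz}\le\theta_{pq}$ for all $p\in R_1$ and $q\in R_2$.*

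*Proof.* Apply $(*)$ to the slope. We obtain $z$ and at least $\delta^2N^2/2$ pairs $(p,q)$ such that $(p,z)\in E$ and $q$ is on or above the line $pz$. For at least half of these pairs, $q$ lies in the same half-plane $H$, which is either $\{x\ge x(z)\}$ or $\{x<x(z)\}$. Call this set of pairs $E_1$.

Put $\psi(p,q)=-\theta_{pz}$ in the first case and $\psi(p,q)=\theta_{pz}$ in the second. Apply $(*)$ to $E_1$ with the coordinates exchanged. We obtain a point $p'$ and a set $E'\subseteq E_1$ of the required size. For each $(p,q)\in E'$, we have $(p',q)\in E_1$, and the line $p'z$ is weakly above the line $pz$ throughout $H$.

Let $R_1$ consist of all $p$ with $x(p)<\xi$ for which this last condition holds. Let $R_2$ consist of all $q\in H$ with $x(q)>\xi$ that are on or above $p'z$. For $p\in R_1$ and $q\in R_2$, the point $q$ is on or above $pz$, as required. ∎

Reflecting in the coordinate axes gives three variants of Lemma 7. One has $\theta_{pz}\ge\theta_{pq}$. The other two have $(z,q)\in E$ in place of $(p,z)\in E$, and have $\theta_{zq}\le\theta_{pq}$ or $\theta_{zq}\ge\theta_{pq}$.

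**Lemma 8.** *Let $X$ be labelled, assume (3), and let $Y\subseteq X$ be a nonempty set all of whose pairs are $G$-tight. Then there are an intersection $R$ of $O(1)$ half-planes and at most two tests with the following properties. The set $Q$ of points of $X\cap R$ passing these tests is short, and*
$$Y\cap R\subseteq Q,\qquad |Y\cap R|\ge n^{-O(1)}|Y|.$$

*Proof.* Put $N=|Y|$. If $N<10n^2$, take a vertical strip containing one point of $Y$ and no other point of $X$.

Otherwise, by Lemma 3, at least $N^2/4$ pairs $p<q$ of $Y$ are not tied. For such pairs the superscripts $\pm$ make no difference at $\theta_{pq}$. Choose a set $E_0$ of at least $N^2/(4(n+1)^4)$ of them on which
$$\bigl(a_p(\theta_{pq}),\,a_q(\theta_{pq}),\,b_p(\theta_{pq}),\,b_q(\theta_{pq})\bigr)=(i,i',j,j')$$
is constant. By (2), $i<i'$ and $j>j'$.

Apply $(*)$ with $\psi(p,q)=x(q)$, and take $\xi$ slightly less than the resulting $x(z)$. At least $n^{-O(1)}N^2$ pairs of $E_0$ then satisfy $x(p)<\xi<x(q)$.

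Starting from these pairs, apply the four versions of Lemma 7 in succession, and intersect the resulting regions. We obtain points $z_1,z_2\in Y$ to the right of $\xi$, points $z_3,z_4\in Y$ to its left, and regions $R_1,R_2$ such that
$$\theta_{pz_1}\le\theta_{pq}\le\theta_{pz_2},\qquad \theta_{z_3q}\le\theta_{pq}\le\theta_{z_4q}\qquad(p\in R_1,\ q\in R_2).\tag{7}$$
We also obtain a set $E^*\subseteq E_0\cap(R_1\times R_2)$ of size at least $n^{-O(1)}N^2$ such that
$$(p,z_1),\ (p,z_2),\ (z_3,q),\ (z_4,q)\in E_0\qquad\text{for all }(p,q)\in E^*.$$

Shrink the regions by imposing the conditions
$$\begin{aligned}
p\in R_1:&\quad a^-_{z_1}(\theta_{pz_1})\ge i',\qquad b^+_{z_2}(\theta_{pz_2})\le j';\\
q\in R_2:&\quad a^+_{z_4}(\theta_{z_4q})\le i,\qquad\ b^-_{z_3}(\theta_{z_3q})\ge j.
\end{aligned}$$
Each condition compares a slope through a fixed point with a fixed number, so it adds one half-plane. We still have $E^*\subseteq R_1\times R_2$. Thus each region contains at least $|E^*|/N\ge n^{-O(1)}N$ points of $Y$.

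Define
$$\begin{aligned}
Q_1&=\{p\in X\cap R_1:\ a_p^+(\theta_{pz_1})\ge i'-G,\quad b_p^-(\theta_{pz_2})\le j'+G\},\\
Q_2&=\{q\in X\cap R_2:\ a_q^-(\theta_{z_4q})\le i+G,\quad b_q^+(\theta_{z_3q})\ge j-G\}.
\end{aligned}$$
Each of these four conditions is either vacuous or compares one threshold of the variable point with its slope to a fixed point. Hence it is a test. Since all pairs of $Y$ are $G$-tight, $Y\cap R_1\subseteq Q_1$ and $Y\cap R_2\subseteq Q_2$.

For $p\in Q_1$ and $q\in Q_2$, (7) gives
$$a_q^-(\theta_{pq})-a_p^+(\theta_{pq})\le i-i'+2G\le2G,$$
$$b_p^-(\theta_{pq})-b_q^+(\theta_{pq})\le j'-j+2G\le2G.$$
By Lemma 5, one of $Q_1,Q_2$ is short. Take that set and its region. ∎

**Lemma 9.** *There is an integer $D=O(\log n)$, depending only on $n$, with the following property. Let $X$ be labelled, assume (3), and suppose that all pairs of $T\subseteq X$ are $G$-tight. Then $X$ has a decision tree of depth at most $D$ in which every leaf meeting $T$ is short.*

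*Proof.* Put $Y_1=T$. While $Y_k$ is nonempty, apply Lemma 8 to it to obtain $R_k$ and $Q_k$, and put $Y_{k+1}=Y_k\setminus R_k$. Since $\log|P|=O(n)$, this stops after $n^{O(1)}$ steps. If $p\in T$ and $k$ is least with $p\in R_k$, then $p\in Y_k\cap R_k\subseteq Q_k$.

The regions involve $n^{O(1)}$ half-planes in total. Perturb these without changing their intersections with $X$, so that their boundary lines are nonvertical, miss $X$, and do not meet one another at the $x$-coordinate of a point of $X$.

A binary search on the $x$-coordinates of the crossings places a point in a vertical slab in which the lines are totally ordered. A second binary search places it in that order. Thus $O(\log n)$ tests determine which regions contain the point. If there is such a region, take the least index $k$ and apply the tests defining $Q_k$. Every leaf meeting $T$ is contained in some $Q_k$, so it is short. ∎

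## 5. From local trees to one partition

In this section $X$ is any finite set with a pseudometric $d$, and $r>0$ and $h\ge1+\log|X|$. Call a partition of $X$ *$M$-stable* if every subset of diameter at most $r$ meets at most $M$ parts. If each part of an $M$-stable partition is given an $M'$-stable partition, the resulting partition of $X$ is $MM'$-stable.

**Lemma 10.** *Given real numbers $t_p$ for $p\in X$, one can choose real numbers $t_p^*$ such that:*

* *for each $p$, there are $q,q'$ within distance $r$ of $p$ with $t_q\le t_p^*\le t_{q'}$;*
* *the partition by the value of $t^*_p$ is $h$-stable.*

*Proof.* Number the distinct values of $t$ as $1,2,\dots$ in increasing order. Let $I_p$ be the smallest interval of integers containing the indices of all $t_q$ with $d(p,q)\le r$. Let $k_p\in I_p$ be divisible by the highest possible power of 2, and let $t_p^*$ be the value with index $k_p$.

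If $d(p,q)\le r$, then $I_p$ and $I_q$ intersect, so their union is an interval. Suppose that $k_p\ne k_q$ have the same 2-adic valuation. Then some integer between them has a larger valuation. It lies in $I_p\cup I_q$, a contradiction.

So on a set of diameter at most $r$, the valuation of $k_p$ determines $k_p$. There are at most $h$ possible valuations. ∎

Suppose that a function $f:X\to\mathbb R$ is also given. Partition $X$ by the value of $t_p^*$ and by whether $f(p)\le t_p^*$. This proves the following.

> $(**)$ There is a $2h$-stable partition such that, for each part $Z$ and each $p\in Z$, some $q\in X$ within distance $r$ of $p$ has $f\le t_q$ throughout $Z$ or $f\ge t_q$ throughout $Z$.

We now extend this to two dimensions.

**Lemma 11.** *Let $\phi:X\to\mathbb R^2$. For each $p\in X$, let $L_p$ be a nonvertical line missing $\phi(X)$. There is a $4h^3$-stable partition of $X$ such that, for each part $Z$ and each $p\in Z$, the set $\phi(Z)$ lies on one side of $L_q$ for some $q\in X$ with $d(p,q)\le3r$.*

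*Proof.* Apply Lemma 10 to the slopes of the lines. Consider one part $Z_1$, with selected slope $\sigma$. For this part use the coordinates $(x,y-\sigma x)$, so that the selected slope becomes 0.

Each $p\in Z_1$ has points $q,q'\in X$ within distance $r$ such that $L_q$ has slope at most 0 and $L_{q'}$ has slope at least 0. If both slopes are 0, take $q'=q$. Choose $z_p\in L_q\cap L_{q'}$. Each of the four closed axis-parallel quadrants with apex $z_p$ lies weakly on one side of $L_q$ or of $L_{q'}$.

Apply $(**)$ within $Z_1$, taking $f(p)$ and $t_p$ to be the first coordinates of $\phi(p)$ and $z_p$. For each resulting part $Z_2$ and each $p\in Z_2$, choose $\pi(p)\in Z_1$ within distance $r$ of $p$ such that $\phi(Z_2)$ lies weakly on one side of the vertical line through $z_{\pi(p)}$.

Apply $(**)$ again within $Z_2$, now using the second coordinates of $\phi(p)$ and $z_{\pi(p)}$. For each resulting part $Z$ and each $p\in Z$, there is $p'\in Z_2$ within distance $r$ of $p$ such that $\phi(Z)$ lies weakly on one side of the horizontal line through $z_{\pi(p')}$.

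Hence $\phi(Z)$ lies in a closed quadrant with apex $z_{\pi(p')}$. It therefore lies weakly on one side of some $L_q$ with $d(p,q)\le3r$, and that line misses $\phi(X)$. The three stability factors are $h$, $2h$ and $2h$. ∎

**Proposition 12.** *Let $X$ have $F$ features, and let $\mathcal S$ be a family of subsets of $X$ that is closed under taking subsets. Suppose that for each $p\in X$ there is a decision tree $\mathcal T_p$ of depth at most $D$ in which every leaf meeting the ball $\{q:d(p,q)\le3Dr\}$ belongs to $\mathcal S$. Then $X$ has a $(4Fh^3)^D$-stable partition into members of $\mathcal S$.*

*Proof.* We may assume that $X$ is nonempty, and we use induction on $D$. If $D=0$, then $X\in\mathcal S$.

Let $D\ge1$. Adding a trivial test if necessary, assume that each $\mathcal T_p$ has a test at its root. As $X$ is finite, this test can be realised by a nonvertical line missing the image of $X$.

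Partition $X$ according to the feature used at the root of $\mathcal T_p$, and apply Lemma 11 to each class. This gives a $4Fh^3$-stable partition.

Let $Z$ be a part and $p\in Z$. There is $q$ with $d(p,q)\le3r$ such that all points of $Z$ give the same answer at the root of $\mathcal T_q$. Restrict the corresponding subtree to $Z$. It has depth at most $D-1$, and each of its leaves is contained in a leaf of $\mathcal T_q$.

The ball of radius $3(D-1)r$ about $p$ lies in the ball of radius $3Dr$ about $q$. So every leaf of the restricted tree that meets the smaller ball belongs to $\mathcal S$. The induction hypothesis therefore applies to every part $Z$, and the result follows. ∎

## 6. Proof of Theorem 1

Take $D$ from Lemma 9, enlarged if necessary so that $D\ge\log(4n)$, and put $K=1000D$.

### One round

Let $X$ have a labelling of type $(A,B)$ with $A+B=n+e$, where $e\ge100K$. Put
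$$g=\lfloor e/30\rfloor,\quad G=3g,\quad m=\Bigl\lfloor\frac e{10K}\Bigr\rfloor-1,\quad \Delta=K(m+1),\quad r=\frac eK.$$
We have $G,\Delta\le e/10$. Also $A,B\ge e$, because $A,B\le n$. Hence (3) holds. Moreover,
$$g\ge e/32\ge3000\log(4n),\qquad 6Dr\le g/4,\qquad 0.08e\le Km\le0.1e.\tag{8}$$

Call a word of length $n+e$ *exceptional* if it has at least 256 unbalanced blocks. In a uniformly random word the blocks are independent, and by Hoeffding's inequality each is unbalanced with probability at most $2\exp(-g/8)$. There are at most $2n$ blocks. By (8), the number of exceptional words is at most
$$2^{n+e}\bigl(4n\exp(-g/8)\bigr)^{256}\le2^{n+e-32g}\le2^n.\tag{9}$$

Set aside the points of $X$ with exceptional words. Split the remaining points into $n^{O(1)}$ classes by their $g$-signatures, and give each class the pseudometric $d(w_p,w_q)$.

By (8) and Lemma 4, all pairs in a ball of radius $3Dr$ within a class are $G$-tight. So Lemma 9 and Proposition 12 apply to each class, with $\mathcal S$ the family of short sets, $F\le2n+1$ and $h=O(n)$. We obtain a partition of the remaining points of $X$ into short sets, such that every set of diameter at most $r$ meets at most
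$$M_1=n^{O(1)}(4Fh^3)^D=2^{O(\log^2n)}$$
parts.

Apply Lemma 6 to each part. Call the resulting labelled sets the *children* of $X$. A child is determined by its part and its record, and its words have length $n+e-Km$.

### Iteration

Generation 0 consists of $P$ with the labelling of Lemma 3, so $e_0=n$. While $e_j\ge100K$, let generation $j+1$ consist of the children of all sets in generation $j$.

The sets of generation $j$ are disjoint, and all have the same word length $n+e_j$. Thus they use the same parameter $m=m_j$, and $e_{j+1}=e_j-Km_j$. By (8), the process stops at a generation $J=O(\log n)$ with $0<e_J<100K$. Put $r_j=e_j/K$, so that
$$r_{j+1}+m_j=r_j.\tag{10}$$
Let $M=2(2n)^{2K}M_1=2^{O(\log^2n)}$.

**Claim.** *Let $W$ be a set of points belonging to sets of generation $j$. If their generation-$j$ words have pairwise distances at most $r_j$, then $W$ meets at most $M^j$ sets of generation $j$.*

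This is trivial for $j=0$. Assume it for $j$, and let $W$ satisfy the hypothesis for $j+1$. Split $W$ into at most $2(2n)^{2K}$ subsets according to the record received in the last round.

By Lemma 6 and (10), the generation-$j$ words of each subset have pairwise distances at most $r_j$. So each subset meets at most $M^j$ sets of generation $j$, and at most $M_1$ parts within each of these. The part and the record determine the child. This proves the claim.

By the claim and Lemma 3, any given word belongs to at most $5n^2M^j$ points of generation $j$. Every point of $P$ is either set aside at some generation or reaches generation $J$. Using (9),
$$|P|\le5n^2M^J\bigl(J\,2^n+2^{n+100K}\bigr)=2^{n+O(\log^3n)}.$$
We have proved that
$$ES_n(n)\le2^{n+O(\log^3n)}.\tag{11}$$

### Arbitrary $\ell$

Let $n$ be large and put $N=ES_n(n)$, so that $N\le4^n$ by (11). Consider a set of $\ell N$ points with no $\ell$ collinear, and choose $N$ of them uniformly at random.

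When distinct points are drawn one at a time, each further point lies on the line through the first two with probability at most $\ell/(\ell N)=1/N$, given that all earlier ones do. So the expected number of collinear $n$-subsets of the sample is at most
$$\binom Nn N^{-(n-2)}\le\frac{N^2}{n!}\le\frac{16^n}{n!}<1.$$
Some sample therefore has no $n$ collinear points, and hence has $n$ points in convex position. Thus $ES_\ell(n)\le\ell\cdot ES_n(n)$ for all $\ell$ and all $n$ above an absolute constant.

Together with (11), this proves Theorem 1 for large $n$. The remaining values follow from monotonicity in $n$, after increasing $C$. ∎

## 7. Proof of Theorem 2

Put $k=n-1$. Let $\Omega$ be the set of the $2^{n-2}$ words $w\in\{0,1\}^k$ with an odd number $|w|$ of ones. Extend each word to all integer indices by $w_{t+k}=1-w_t$. Define $H_w:\mathbb Z\to\frac12+\mathbb Z$ by
$$H_w(0)=-|w|/2,\qquad H_w(t)-H_w(t-1)=w_t.$$
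This function is nondecreasing, and
$$H_w(t)+H_w(t+k)=t,\qquad H_w(t+2k)=H_w(t)+k.\tag{12}$$
In particular, its values at $0,\dots,k-1$ determine $w$.

**Grouping the words.** If there is an odd $\tau\in[1,k-1]$ with $w_\tau\ne w_{\tau+1}$, take the least one, and pair $w$ with the word obtained by swapping these two letters. Among the times $0,\dots,k-1$, the two functions differ only at this *swap time* $\tau$, where they differ by 1.

This splits $\Omega$ into *groups* of size one or two. If $n$ is odd, there are no singletons, because $|w|$ is odd. If $n$ is even, there are exactly $2^{n/2-1}$ singletons.

List $0,\dots,k-1$ as $t_1,\dots,t_k$, with the even numbers first and then the odd numbers in decreasing order. Suppose that $w$ has swap time $\tau$, and that $H_u$ agrees with $H_w$ at all times listed before $\tau$. At an odd time $t$ with $1\le t<\tau$, we have $H_w(t+1)-H_w(t-1)\in\{0,2\}$, which forces $H_u(t)=H_w(t)$. Only two values are possible at $\tau$, so $u$ is in the group of $w$.

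Consequently, for words in different groups, the first listed time at which their functions differ precedes any swap time of either group.

**The points.** Let $v_t=(\cos(\pi t/k),\sin(\pi t/k))$. For a small $\varepsilon>0$, put
$$p_w=\sum_{i=1}^k\varepsilon^iH_w(t_i)\,v_{t_i}.$$
For each singleton $\{w\}$, take the point $p_w$. For each pair $\{w,w'\}$ with swap time $\tau$, take $\ell-1$ distinct points on the segment $p_wp_{w'}$, which is parallel to $v_\tau$.

Let $p,q$ be points from different groups, and let $w,u$ be any words of those respective groups. If $t_i$ is the first listed time at which $H_w$ and $H_u$ differ, then
$$q-p=\varepsilon^i\bigl(H_u(t_i)-H_w(t_i)\bigr)v_{t_i}+O_k(\varepsilon^{i+1}).$$
By (12) and $v_{t+k}=-v_t$, the following holds once $\varepsilon$ is small enough:

> $(\dagger)$ The direction of $q-p$ makes an angle less than $\pi/(2k)$ with some $v_t$, and $H_u(t)\ge H_w(t)+1$ for every such $t$.

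Translate the points of each group by a sufficiently small generic vector. This preserves $(\dagger)$ and ensures that any three collinear points belong to one group. So there are no $\ell$ collinear points.

**Convex polygons.** Let $q_1,\dots,q_s$, with $s\ge3$, be the vertices of a convex polygon in counterclockwise order. At most two vertices come from each group. Assign to each vertex a word of its group. If two vertices come from one group, give them different words, in the same order along the segment as $p_w,p_{w'}$. Then $(\dagger)$ holds for every edge, including edges within a group.

Write $H_i$ for the function assigned to $q_i$, with indices taken cyclically. Round the increasing direction angles of the edges $q_iq_{i+1}$ to the nearest multiples $\pi\nu_i/k$. We obtain integers $\nu_1\le\dots\le\nu_s\le\nu_{s+1}=\nu_1+2k$. By monotonicity and $(\dagger)$,
$$H_{i+1}(\nu_{i+1})\ge H_{i+1}(\nu_i)\ge H_i(\nu_i)+1.$$
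Summing gives $H_1(\nu_1+2k)\ge H_1(\nu_1)+s$. By (12), $s\le k=n-1$.

For odd $n$, the construction has $(\ell-1)2^{n-3}$ points. For even $n$, it has
$$(\ell-1)\bigl(2^{n-3}-2^{n/2-2}\bigr)+2^{n/2-1}=(\ell-1)2^{n-3}-(\ell-3)2^{n/2-2}$$
points. ∎
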